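# Global solutions of the three-dimensional cubic Schrödinger equation with Gibbs initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global stationary solutions of the renormalized defocusing cubic NLS on $\mathbb T^3$ and on $\mathbb R^3$ whose law at every time is the complex $\Phi^4_3$ measure. The coupling and the mass are arbitrary. The solutions are continuum limits of the lattice NLS in thermal equilibrium. The estimates hold for the equilibrium stochastic complex Ginzburg–Landau equation uniformly in the viscosity, so they also give its inviscid limit along subsequences. The nonlinearity does not exist at a fixed time, and we show that dispersion alone makes its time integral converge. We do not prove uniqueness.

## 1. Introduction

### 1.1 The problem and earlier results

Consider, in three dimensions,
$$\partial_tu=(\mu+i)\big(\Delta u-u-\lambda|u|^2u+\infty\cdot u\big)+\sqrt{2\mu}\,\xi,\qquad \mu\ge0,\ \lambda>0, \tag{1.1}$$
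where $\xi$ is complex space-time white noise. For every $\mu$, the complex $\Phi^4_3$ measure is formally invariant.

For $\mu>0$ this is a stochastic complex Ginzburg–Landau equation. On $\mathbb T^3$, Hoshino, Inahama and Naganuma [HIN] proved local well-posedness. Hoshino [H] proved global well-posedness for $\mu>1/(2\sqrt2)$, allowing a more general cubic coefficient. Both results rely on parabolic smoothing. The limit $\mu\to0$ was treated by Kuksin and Shirikyan [KS] for smooth noise, and by Zine [Z] for white noise on $\mathbb T^2$.

For $\mu=0$, (1.1) is the defocusing cubic NLS. The construction of its Gibbs dynamics is a problem going back to Lebowitz, Rose and Speer [LRS]. The main known results are these.

* Bourgain [B1, B2] solved it on $\mathbb T$ and $\mathbb T^2$. Deng, Nahmod and Yue [DNY1] treated all defocusing odd powers on $\mathbb T^2$.
* In three dimensions it is solved for radial data on a ball [BB], for Hartree nonlinearities [DNY2], and for the cubic wave equation [BDNY]. The cubic NLS on $\mathbb T^3$ is the case left open in [BDNY, Figure 1]. It is critical for the probabilistic scaling of [DNY1].
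* Stationary solutions without uniqueness, in the sense of Albeverio and Cruzeiro [AC], have been constructed for several dispersive equations [BTT], including NLS on $\mathbb T^2$ [OT] and on $\mathbb R^2$ [BL].

To my knowledge, no solutions of the cubic NLS with $\Phi^4_3$ data were known, even locally in time or without uniqueness. The usual compactness method needs the nonlinearity to be an integrable function on the Gibbs ensemble. In three dimensions the variance of the renormalized cube diverges logarithmically, even after testing in space.

### 1.2 Results

Fix $\lambda>0$ and $m\in\mathbb R$. Fix a smooth even $\chi:\mathbb R^3\to[0,1]$, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$. The letters $I,J,K,L,M,N$ range over $1,2,4,\dots$. Let $\mu\in[0,1]$ and $\zeta=\mu+i$.

We work on $\mathbb T^3_\ell=(\mathbb R/\ell\mathbb Z)^3$ with $\ell\in\mathbb N$, on $\mathbb T^3_\infty=\mathbb R^3$, and on the lattice $\Lambda=(N^{-1}\mathbb Z/\ell\mathbb Z)^3$ with $\int_\Lambda=N^{-3}\sum$. In each case let $A=1-\Delta$, using the nearest-neighbour Laplacian on $\Lambda$, and let $G$ be the kernel of $A^{-1}$. Let $P_K$ be the Fourier multiplier $\chi(k/K)$, except that on $\Lambda$ we set $P_K=\mathrm{Id}$ for $K\ge2N$. Define
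$$F_K(u)=\lambda|P_Ku|^2P_Ku-a_KP_Ku,\qquad a_K=2\lambda(P_K^2G)(0)-2\lambda^2\int(P_KG)^3-m. \tag{1.2}$$
These are the usual linear and logarithmic counterterms.

On $\Lambda$ put $F=F_{2N}$. The Gibbs measure
$$\rho_{N,\ell}(du)\propto\exp\Big(-\int_\Lambda \big(\bar uAu+\tfrac\lambda2|u|^4-a_{2N}|u|^2\big)\Big)du$$
is invariant for the finite-dimensional equation
$$du=-\zeta\,(Au+F(u))\,dt+\sqrt{2\mu}\,dW. \tag{1.3}$$
Here $W$ is a complex cylindrical Wiener process with $\mathbb E|\langle W(t),f\rangle|^2=|t|\,\|f\|_{L^2}^2$. For $\mu=0$, (1.3) is the deterministic lattice NLS.

Extend lattice functions to $\mathbb R^3$ by the linear map $\iota:e^{ikx}\mapsto\chi(k/N)e^{ikx}$, where $k\in(-\pi N,\pi N]^3$. Let $\mathcal X$ be the Fréchet space of distributions on $\mathbb R^3$ with
$$\sup_{L,x}L^{-1/2-\varepsilon}\langle x\rangle^{-\varepsilon}|P_Lf(x)|<\infty\quad\text{for all }\varepsilon>0.$$
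Its periodic elements form $\mathcal C^{-1/2-}(\mathbb T^3_\ell)$. As in [GH], a *$\Phi^4_3$ measure* on $\mathbb T^3_{\ell_*}$ is any limit point of $\iota_*\rho_{N,\ell}$ as $N\to\infty$ and $\ell\to\ell_*\in\mathbb N\cup\{\infty\}$.

**Theorem 1.** Let $u_{N,\ell,\mu}$ be the stationary solution of (1.3) with marginal $\rho_{N,\ell}$. The laws of $\iota u_{N,\ell,\mu}$, over all $N$, $\ell$ and $\mu\in[0,1]$, are tight in $C(\mathbb R;\mathcal X)$.

Let $u$ be any limit in law as $N\to\infty$, $\ell\to\ell_*$ and $\mu\to\mu_*$. Then:

**(a)** The process $u$ is stationary, and $u(t)$ has the $\Phi^4_3$ law $\rho=\lim\iota_*\rho_{N,\ell}$.

**(b)** Almost surely, $\int_0^tF_K(u(s))\,ds$ converges in $\mathcal S'$ as $K\to\infty$, locally uniformly in $t$, and
$$u(t)-u(0)=-(\mu_*+i)\lim_{K\to\infty}\int_0^t\big(Au+F_K(u)\big)\,ds+\sqrt{2\mu_*}\,W(t). \tag{1.4}$$
Here $W$ is a cylindrical Wiener process on $\mathbb T^3_{\ell_*}$ whose future increments are independent of the past of $u$. The same $u$ satisfies (1.4) for every choice of $\chi$.

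**(c)** If $\mu_*=0$, then for all $L$, $x$ and $1\le p<\infty$,
$$\big(\mathbb E|P_Lu(t,x)-P_Lu(0,x)|^p\big)^{1/p}\asymp t\sqrt{\log(1/t)}\qquad(t\downarrow0).$$

**(d)** Suppose that $\ell_*<\infty$ and that $\mu=0$ along the sequence. Then the renormalized mass $\lim_K\int(|P_Ku|^2-(P_K^2G)(0))$ exists $\rho$-almost surely. For each $t$, it is almost surely the same for $u(t)$ and $u(0)$.

**Corollary 2.** Let $\rho$ be any $\Phi^4_3$ measure on $\mathbb T^3_\ell$ or on $\mathbb R^3$.

1. For $\rho$-almost every $u_0$, the equation
$$i\partial_tu+\Delta u=u+\lim_{K\to\infty}F_K(u),\qquad u(0)=u_0,$$
has a global solution in $C(\mathbb R;\mathcal X)$, in the sense of (1.4). There is a probability measure on such solutions under which $u(t)$ has law $\rho$ for all $t$.
2. For every $\mu\in(0,1]$, Theorem 1 gives a global stationary solution of (1.1) with marginal $\rho$. As $\mu\to0$ these solutions are tight, and every limit point is a stationary solution of NLS with marginal $\rho$.

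Part (c) shows that the nonlinearity survives the limit. It also shows that the time integral in (1.4) is necessary, since a $\rho$-integrable vector field would give increments of order $t$.

We do not prove that $u(t)$ is determined by $u(0)$, so the strong form of the invariance problem remains open. For $\mu>0$, solutions are meant in the sense of (1.4), and we do not identify them with those of [HIN].

### 1.3 Method

The main estimate (Theorem 8) says that $\int_0^t(F_K-F_{K/2})(u)\,ds$ decays like a power of $K$, uniformly in $N$, $\ell$ and $\mu$. We write the integrand as a time derivative plus a remainder, in the spirit of normal forms [S]. By stationarity, the remainder only has to be estimated under the Gibbs measure. For this we use an auxiliary *parabolic* equation with the same invariant measure.

The remainder has a quintic term of order one, which the logarithmic counterterm cancels exactly; see (2.4). It also contains the divergent nonlinearity $F$ itself. We replace $F$ by $F_M$, with $M$ a large power of $K$, and bound the error by a sublinear power of the quantity being estimated.

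Drifts defined only after time integration appear in the theory of energy solutions [GoJ, GuJ], where the gain comes from dissipation. Section 3 proves the volume-uniform $\Phi^4_3$ bounds that we need. It uses the paracontrolled ansatz [GIP, CC, MW, H], the stationary lattice coupling of [GH], the scaling idea of [MoW], and moment norms as in [LOTT]. No result from these papers is assumed.

## 2. Gaussian estimates

Until Section 6 we work on $\Lambda$. Implicit constants may depend on $\lambda,m,\chi$ and on moment exponents, but never on $N,\ell,\mu$. Fix
$$\eta=1/3600,\qquad\kappa=\eta/60,\qquad\Gamma=200/\kappa .$$

### 2.1 Conventions

Frequencies lie in $\frac{2\pi}\ell\mathbb Z^3$ modulo $2\pi N$. We write $\int dk=\ell^{-3}\sum_k$, and $|k|$ is the distance to $0$. The symbol of $A$ is
$$\omega(k)=1+4N^2\sum_{j=1}^3\sin^2\big(k^{(j)}/2N\big)\asymp\langle k\rangle^2,$$
and $\omega_j$ stands for $\omega(k_j)$.

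The symbol of $P_J$ is $1$ for $|k|\le J$ and $0$ for $|k|\ge3J$. Put $\Pi_1=P_1$, $\Pi_J=P_J-P_{J/2}$ and $\tilde\Pi_J=\sum_{J/4\le I\le4J}\Pi_I$. Then $\tilde\Pi_J\Pi_J=\Pi_J$, and $\Pi_J=0$ for $J>2N$.

All random fields below are stationary in space, and those of Sections 2–4 are also stationary in time. We write $\|f\|_p$ for the $L^p(\mathbb P)$ norm of $f$ at one point. For $z=(t,x)$ let $|z|=|t|^{1/2}+|x|$ and $\delta_zf=f(\cdot-z)-f$.

For a convolution operator $T$ in space or in space-time, let
$$|T|_J=\int(1+J|z|)\,|T|(dz).$$
Thus $\|Tf\|_p\le|T|_J\|f\|_p$. Integrating by parts five times in the Fourier formula for the kernel on $N^{-1}\mathbb Z^3$, and then periodizing, gives the standard bounds
$$|P_J|_J+J^{-2}|AP_J|_J\lesssim1,\qquad |e^{-sA}\Pi_J|_J\lesssim e^{-csJ^2},\qquad |e^{-s\zeta A}P_J|_J\lesssim(1+sJ^2)^5, \tag{2.1}$$
the last for $J\le 2N$. Likewise $\|\delta_xP_Jf\|_p\lesssim J|x|\,\|f\|_p$. The operator $\mathcal If(t)=\int_0^\infty e^{-sA}f(t-s)\,ds$ therefore satisfies $|\mathcal I\Pi_J|_J\lesssim J^{-2}$.

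A *filter* is a spatial Fourier multiplier $B$ with an even symbol and $|\hat B|\le1$. Put $[B]_J=1+|B|_J$.

### 2.2 Wick polynomials

Let $X$ be the stationary solution of $dX=-AX\,dt+\sqrt2\,dW$. Its mode $k$ has covariance $e^{-|t|\omega}/\omega$. Let
$$q(a,b,c)=\tfrac\lambda3(\bar abc+a\bar bc+ab\bar c),\qquad q(a)=q(a,a,a).$$
For a filter $B$, set $c_B=\mathbb E|BX|^2$ and
$$Q_B(u)=q(Bu)-2\lambda c_BBu,\qquad Q'_B(u)=3q(Bu,Bu,\cdot)-2\lambda c_B .$$
The values of $Q'_B(u)$ are real-linear maps of $\mathbb C$, and $dQ_B(u)[h]=Q_B'(u)Bh$. Write
$$Q_M=Q_{P_M},\qquad X_2=Q'_{\rm Id}(X),\qquad X_3=Q_{\rm Id}(X),\qquad Y=\mathcal IX_3 .$$

On Gaussian polynomials of bounded degree, all $L^p$ norms are equivalent. Let $S_f$ be the spatial spectral density of a centred field $f$, so that $\|Bf\|_2^2=\int|\hat B|^2S_f\,dk$. Wick's theorem and the bound $\int\langle k'\rangle^{-2}\langle k-k'\rangle^{-2}dk'\lesssim\langle k\rangle^{-1}$ give
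$$S_{BX}\lesssim\langle k\rangle^{-2},\qquad S_{Q'_B(X)}\lesssim\langle k\rangle^{-1},\qquad S_{Q_M(X)}\lesssim\log 2M. \tag{2.2}$$
In particular $\|\Pi_J\mathcal IX_2\|_p\lesssim J^{-1}$.

Uniformly in the time frequency, the space-time spectral density of $X_3$ is at most a constant times
$$\iint_{k_1-k_2+k_3=k}\frac1{\omega_1\omega_2\omega_3(\omega_1+\omega_2+\omega_3)}\lesssim\int\frac{\langle k_1\rangle^{-2}\langle k-k_1\rangle^{-1}}{\langle k\rangle^2+\langle k_1\rangle^2}\,dk_1\lesssim\langle k\rangle^{-2}.$$
So the space-time spectral density of $Y$ is at most a constant times that of $A^{-1/2}X$. Hence
$$S_Y\lesssim\langle k\rangle^{-4},\qquad\|Y\|_p\lesssim1,\qquad\|\delta_zY\|_p\lesssim|z|^{1/3}. \tag{2.3}$$

Next define
$$b_B=\mathbb E[Q_B'(X)\,B\mathcal IX_2],\qquad\gamma_B=\mathbb E[Q_B'(X)\,\zeta BX_2].$$
We have $Q'_B(X)h=\lambda\big(2(|BX|^2-c_B)h+(BX)^2\bar h\big)$. By Wick's theorem, $b_B$ and $\gamma_B$ act as multiplication by
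$$\lambda^2\iint_{k_1-k_2+k_3=0}\frac{\hat B(k_1)\overline{\hat B(k_2)}\hat B(k_3)}{\omega_1\omega_2\omega_3}\,\psi,$$
where $\psi=(4\omega_3+2\omega_2)/(\omega_1+\omega_2+\omega_3)$ for $b_B$, and $\psi=4\zeta\omega_3+2\bar\zeta\omega_2$ for $\gamma_B$. After symmetrizing in $k_1$ and $k_3$, these weights become $2$ and $2(\zeta\omega_1+\bar\zeta\omega_2+\zeta\omega_3)$. This gives two identities:
$$F_K=Q_K+(b_{P_K}+m)P_K,\qquad\qquad \frac d{ds}\,b_{e^{-s\zeta A}B}=-\gamma_{e^{-s\zeta A}B}. \tag{2.4}$$

### 2.3 Products

Given $J$ and a filter $B$, put
$$\Xi_1=P_{16J}BX,\qquad\Xi_2=P_{16J}Q'_B(X),\qquad\Upsilon_2=TX_2,\qquad\Upsilon_3=TQ_M(X),$$
in either of two cases:

* **(i)** $T=J^2B\Pi_J\mathcal I$ and $M=2N$.
* **(ii)** $T=\zeta B$, with $\hat B$ supported in $|k|\le3J$, $J\ge2$ and $M=J^\Gamma$.

In both cases $|T|_J\lesssim[B]_J$, the $\Upsilon_j$ have frequencies $|k|\le3J$, and $S_{\Upsilon_3}\lesssim\log2J$. Also $\|\Xi_j\|_p\lesssim J^{j/2}$, $\|\Upsilon_2\|_p\lesssim J$ and $\|\Upsilon_3\|_p\lesssim J^{3/2}\log2J$.

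**Lemma 3.** Let $\beta=\mathbb E[\Xi_2\Upsilon_2]$, and let $\Theta$ be either $\Xi_2\Upsilon_2-\beta$ or the real tensor product $\Xi_1\otimes\Upsilon_3$. Then
$$\|P_L\Theta\|_p\lesssim[B]_J\min(L,J)\,J\log2J\qquad\text{for all }L, \tag{2.5}$$
$$\|P_L(\Xi_2\Upsilon_3-\beta X)\|_p\lesssim[B]_J\,L^{3/2}J\log2J\qquad\text{for }L\le J. \tag{2.6}$$

*Proof.* Take $p=2$ and expand each product by the number of contractions between its two factors. All the products have frequencies $|k|\le64J$, so we may assume $L\le 64J$. Apart from the double contractions, it is enough to bound the spectral densities by $J^2\langle k\rangle^{-1}\log2J$ for (2.5), and by $J^2\log2J$ for (2.6).

*No contraction.* The density is at most $C\,S_\Xi*S_\Upsilon$. By (2.2), this is $O(J)$ for $\Xi_2\Upsilon_2$, $O(J\log2J)$ for $\Xi_1\otimes\Upsilon_3$, and $O(J^2\log2J)$ for $\Xi_2\Upsilon_3$.

*One contraction.* By Minkowski's inequality we may replace $T$ by a space-time translation, at the cost of a factor $|T|_J$. Let $k_1$ be the frequency of the uncontracted factor of $\Xi$, with $k_1=0$ for $\Xi_1$. Because of $P_{16J}$, the contraction contributes at most
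$$C\int_{|k'+k_1|\le48J}\langle k'\rangle^{-2}dk'\lesssim J^3(J+|k_1|)^{-2}\le J.$$
For both choices of $\Theta$, the density is therefore $O(J^2\langle k\rangle^{-1})$. For $\Xi_2\Upsilon_3$ it is at most
$$C\int J^6(J+|k_1|)^{-4}\langle k_1\rangle^{-2}\langle k-k_1\rangle^{-1}dk_1\lesssim J^2\log2J.$$

*Two contractions.* For $\Xi_2\Upsilon_2$ this term is $\beta$. For $\Xi_2\Upsilon_3$ it is $\int\nu(dz)\,P_MX(\cdot-z)$, where
$$\nu(dz)=\mathbb E[\Xi_2(0)\,T(dz)\,X_2(-z)].$$
Here we used that $P_M=1$ on the support of $\hat B$. The total mass of $\nu$ is $\beta$. Since $\Xi_2$ is correlated only with $P_{64J}X_2$, we have $|\nu|\lesssim J^2|T|$. Finally $P_LP_M=P_L$ and $\|\delta_zP_LX\|_2\lesssim L^{3/2}|z|$. So, after applying $P_L$, this term differs from $\beta P_LX$ by $O([B]_JL^{3/2}J)$. ∎

## 3. The structure of the Gibbs measure

Let $\Phi$ solve $d\Phi=-(A\Phi+F(\Phi))\,dt+\sqrt2\,dW$ with the same noise as $X$. Apply the Krylov–Bogoliubov argument to the pair, starting from the product of the two invariant measures. This gives a version of $(\Phi,X)$ that is stationary in space and time, with $\Phi(t)\sim\rho_{N,\ell}$. Then
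$$v:=\Phi-X=-\mathcal IF(\Phi).$$
Define
$$R_L=\Pi_L(F(\Phi)-X_3)-(\Pi_LX_2)v,$$
$$U^B_J=Q'_B(X)BP_Jv+3q(BX,BP_Jv,BP_Jv),\qquad\beta^B_J=\mathbb E[Q'_B(X)\,B\Pi_J\mathcal IX_2].$$
Then $|\beta_J^B|\lesssim1$, $\sum_J\beta^B_J=b_B$, and
$$Q_B(\Phi)=Q_B(X)+U^B_{2N}+q(Bv). \tag{3.1}$$

**Proposition 4.** For every $p<\infty$,
$$\|v\|_p\lesssim1,\qquad\|\delta_zv\|_p\lesssim|z|^{1/3},\qquad\|R_L\|_p\lesssim L^{2/3}. \tag{3.2}$$
Moreover, for every filter $B$ and all $L<J$,
$$\|P_L(U^B_J-U^B_{J/2}+\beta^B_J\Phi)\|_p+\|P_L(BX\otimes B\Pi_Jv)\|_p\lesssim[B]_J^3\,L^{3/2}J^{-1/30}. \tag{3.3}$$

*Proof.* Fix $n\ge12$. Let $V\ge1$ be the least number such that
$$\|v\|_n\le V\qquad\text{and}\qquad\|R_L\|_{n/3}\le V^3L^{2/3}\ \text{ for all }L.$$
It is finite because $\Lambda$ is finite. We shall show that $V\lesssim1$.

For $0<\theta\le3$, write $f=O_\theta(a)$ if $\|f\|_{n/\theta}\lesssim aV^\theta$. This statement weakens as $\theta$ increases. By Hölder's inequality:

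* $O_\theta(a)\,O_{\theta'}(a')=O_{\theta+\theta'}(aa')$.
* A field that is both $O_\theta(a)$ and $O_{\theta'}(a')$ is $O_{s\theta+(1-s)\theta'}(a^sa'^{\,1-s})$ for $0\le s\le1$.

A Gaussian polynomial with $L^2$ norm $a$ is $O_\varepsilon(a)$ for every $\varepsilon>0$.

*Step 1: regularity of $v$.* Put $w=v+Y=-\mathcal I(F(\Phi)-X_3)$, so that $w=O_1(1)$. Since
$$\Pi_J(F(\Phi)-X_3)=R_J+(\Pi_JX_2)v=O_3(J),$$
we have $\Pi_Jw=O_3(J^{-1})$ and $\partial_t\Pi_Jw=O_3(J)$. Hence $\delta_z\Pi_Jw=O_3(\min(J^{-1},|z|))$, and summing over $J$ gives $\delta_zw=O_3(|z|^{8/9})$. Interpolating with $O_1(1)$ at $s=3/8$ and using (2.3), we get
$$\delta_zv=O_{7/4}(|z|^{1/3}). \tag{3.4}$$

This has two consequences. First, for a convolution operator $T$ and a Gaussian polynomial $\Xi$,
$$T(\Xi v)-(T\Xi)v=\int T(dz)\,\Xi(\cdot-z)\,\delta_zv=O_2\big(|T|_J\,\|\Xi\|_2\,J^{-1/3}\big). \tag{3.5}$$
Second, let $\Theta$ be as in Lemma 3, and let $f$ be either $v$ or $\tilde v:=B(P_J+P_{J/2})v$. By (3.4), $\Pi_If=O_{7/4}([B]_JI^{-1/3})$. So (2.5) gives
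$$P_L(\Theta f)=P_L(P_{8L}\Theta\,P_Lf)+\sum_{I>L}P_L(P_{8I}\Theta\,\Pi_If)=O_2\big([B]_J^2(LJ+J^{5/3})\log2J\big). \tag{3.6}$$

*Step 2: one dyadic scale.* Use the notation of case (i), and suppress factors $[B]_J^3$. Put
$$r=B\Pi_Jw+J^{-2}\Upsilon_2v.$$
Clearly $r=O_{1+\varepsilon}(1)$. Also $B\Pi_Jw=-B\mathcal I\tilde\Pi_J(R_J+(\Pi_JX_2)v)$, so (3.5) gives $r=O_3(J^{-4/3})$. Interpolating at $s=4/5$ and at $s=2/5$ yields
$$B\Pi_Jv=-J^{-2}(\Upsilon_3+\Upsilon_2v)+O_{2.7}(J^{-16/15})=-J^{-2}\Upsilon_3+O_{1.85}(J^{-8/15}). \tag{3.7}$$

For $L<J$, the frequency supports give
$$P_L(U_J^B-U^B_{J/2})=P_L(\Xi_2\,B\Pi_Jv)+3P_L\,q(\Xi_1,B\Pi_Jv,\tilde v).$$
Insert the first expansion of (3.7) in the first term, and the second expansion in the second term. Both remainders contribute $O_{2.9}(J^{-1/30})$. Apply (2.6) and (3.6) to the explicit terms, noting that $J^{-2}\beta=\beta_J^B$. Their main part is $-\beta^B_JP_L(X+v)$, and we obtain
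$$P_L(U^B_J-U^B_{J/2}+\beta^B_J\Phi)=O_2(L^{3/2}J^{-5/6})+O_{2.9}(J^{-1/30}). \tag{3.8}$$

*Step 3: the remainder.* Take $B=\mathrm{Id}$. By (2.4) and (3.1),
$$F(\Phi)-X_3-q(v)=U_L+\Big(m+\sum_{J\le L}\beta_J\Big)\Phi+\sum_{J>L}(U_J-U_{J/2}+\beta_J\Phi).$$
Apply $\Pi_L$. In $\Pi_LU_L$ we may insert $P_{16L}$ in front of $X_2$ and $X$. Then (3.4) and (3.5) give
$$\Pi_LU_L=(\Pi_LX_2)v+O_{2.1}(L^{2/3}).$$
The middle term becomes $O_1(L^{1/2}\log2L)$. The last sum is bounded by (3.8). Therefore
$$R_L=\Pi_Lq(v)+O_{2.1}(L^{2/3})+O_{2.9}(1). \tag{3.9}$$

*Step 4: coercivity.* By (3.9),
$$(\partial_t+A)w+q(v)=-\sum_L\sum_{j=1}^3\tilde\Pi_Lf_{L,j},$$
where $f_{L,j}=O_\theta(L^\alpha)$ with $(\theta,\alpha)=(1.1,1)$, $(2.1,\frac23)$ and $(2.9,0)$ respectively. In each case $\theta+\alpha\le2.9$. With $\theta'=\theta+1/20$, this implies
$$\sigma_{L,j}:=\big(L^{\theta'-3}\|f_{L,j}\|_{n/\theta'}\big)^{1/\theta'}\lesssim L^{-1/60}V^{59/60}.$$
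Split $f_{L,j}=f^{\le}_{L,j}+f^>_{L,j}$ according to whether $|f_{L,j}|\le L^3$. Since $1<\theta'<3$,
$$\|f^\le_{L,j}\|_n\le L^2\sigma_{L,j},\qquad\|f^>_{L,j}\|_{n/3}\le\sigma_{L,j}^3 .$$
Put $h=Y+\sum\mathcal I\tilde\Pi_Lf^\le_{L,j}$, $f=-\sum\tilde\Pi_Lf_{L,j}^>$ and $y=v+h$. Then
$$(\partial_t+A)y+q(y-h)=f,\qquad\|h\|_n+\|f\|_{n/3}^{1/3}\lesssim V^{59/60}.$$

Multiply the equation by $|y|^{n-4}\bar y$, and take real parts and expectations. The time derivative contributes zero, by stationarity. The term with $A$ is nonnegative, by convexity of $|\cdot|^{n-2}$ and translation invariance. Also
$$\operatorname{Re}\big(\bar y\,q(y-h)\big)\ge\tfrac\lambda2|y|^4-C|y||h|^3.$$
Hölder's inequality now gives $\|y\|_n^3\lesssim\|f\|_{n/3}+\|h\|_n^3$. Thus $\|v\|_n\lesssim V^{59/60}$.

By (3.9), it follows that $\|R_L\|_{n/3}\lesssim V^{59/20}L^{2/3}$. Hence $V\lesssim V^{59/60}$, and so $V\lesssim1$.

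Since $n$ is arbitrary, (3.2) follows. The first bound in (3.3) is (3.8). The second follows from (3.7) and (2.5). ∎

From now on, $O(a)$ denotes a field with $\|\cdot\|_p\lesssim a$ for every $p<\infty$. Estimates (3.5) and (3.6) hold in this sense.

## 4. Two expansions under the Gibbs measure

Let $K_0$ be a large absolute constant.

**Lemma 5 (cubic terms).** Let $B,B'$ be filters whose symbols are supported in $|k|\le3K$ and agree on $|k|\le K/2$. Put $D=Q_B-Q_{B'}$. Then
$$P_L\big(D(\Phi)+(b_B-b_{B'})\Phi-D(X)\big)=O\big(([B]_K+[B']_K)^3L^8K^{-1/120}\big).$$

*Proof.* We suppress the filter norms. The left side is always $O(K^{3/2}+L^{1/2}\log2K)$. This suffices if $K<K_0$ or $L>K^{1/4}$.

Otherwise choose $I\in[K^{1/4},2K^{1/4})$ and use (3.1). Summing (3.3) over $I<J\le8K$ gives
$$P_L(U^B_{2N}+b_B\Phi)=P_L\Big(U^B_I+\sum_{J\le I}\beta^B_J\Phi\Big)+O(L^{3/2}K^{-1/120}),$$
since the terms with $J>8K$ vanish. The same holds for $B'$.

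We have $BP_{16I}=B'P_{16I}$. Put $\Xi=P_{16I}(Q'_B(X)-Q'_{B'}(X))$. Then
$$P_L(U_I^B-U_I^{B'})=P_L(\Xi\,BP_Iv),\qquad\sum_{J\le I}(\beta^B_J-\beta_J^{B'})=\mathbb E[\Xi\,BP_I\mathcal IX_2].$$
Both Gaussian factors in $\Xi$ have frequency at least $K/4$. So $S_\Xi\lesssim K^{-1}$, and $\Xi=O(I^{3/2}K^{-1/2})=O(K^{-1/8})$.

Finally $(B-B')v=(B-B')(v-P_Iv)=O(I^{-1/3})$, which controls $q(Bv)-q(B'v)$. ∎

Take $B=P_K$ and $B'=P_{K/2}$. By (2.4),
$$P_L\big((F_K-F_{K/2})(\Phi)-(Q_K-Q_{K/2})(X)\big)=O(L^8K^{-1/120}).$$
For $L\le K/8$ this is the lemma, and for larger $L$ it is trivial. Summing over $K\le M$ and over $K>M$ gives
$$P_LF_M(\Phi)=P_LQ_M(X)+O(L^8)=O\big(L^8\sqrt{\log2M}\big), \tag{4.1}$$
$$P_L\big(F_M(\Phi)-Q_M(X)\big)=P_L\big(F(\Phi)-X_3\big)+O(L^8M^{-1/120}). \tag{4.2}$$

**Lemma 6 (quintic terms).** Let $K\ge2$, $M=K^\Gamma$ and $L\le K$. Let $B$ be a filter with symbol supported in $|k|\le3K$. Then
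$$P_L\big(dQ_B(\Phi)[\zeta F_M(\Phi)]-\gamma_B\Phi\big)=O\big([B]_K^3\,L^{3/2}K^{5/3}\log2K\big).$$

*Proof.* Use the notation of case (ii) with $J=K$, so that $\beta=\gamma_B$. We again suppress the filter norms.

By (3.2), $P_{4K}(F(\Phi)-X_3)=(P_{4K}X_2)v+O(K^{2/3})$. Together with (4.2) and (3.5), this gives
$$\zeta BF_M(\Phi)=\Upsilon_3+\Upsilon_2v+O(K^{2/3}).$$
Also $Q'_B(\Phi)=\Xi_2+6q(\Xi_1,Bv,\cdot)+O(1)$. Multiplying the two expansions,
$$dQ_B(\Phi)[\zeta F_M(\Phi)]=\Xi_2\Upsilon_3+\Xi_2\Upsilon_2v+6q(\Xi_1,\Upsilon_3,Bv)+O(K^{5/3}).$$
Apply $P_L$ and use (2.6) and (3.6). Up to the stated error, the three explicit terms become $\gamma_BP_LX$, $\gamma_BP_Lv$ and $0$. ∎

## 5. The normal form and the main estimate

Let $\mathcal L_0$ be the generator of the linear equation $du=-\zeta Au\,dt+\sqrt{2\mu}\,dW$.

Started at $u$, the solution of this equation at time $s$ is $e^{-s\zeta A}u$ plus a circular Gaussian field. After applying a filter $B$, that field has variance $c_B-c_{e^{-s\zeta A}B}$. For a circular Gaussian variable $\psi$, we have $\mathbb E\,q(a+\psi)=q(a)+2\lambda\,\mathbb E|\psi|^2\,a$. It follows that
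$$e^{s\mathcal L_0}Q_B=Q_{e^{-s\zeta A}B}. \tag{5.1}$$

Fix $K_0\le K\le2N$ and $L\le K^{1/4}$. Define
$$\tau=K^{-2+\eta},\qquad M=K^\Gamma,\qquad B_s=e^{-s\zeta A}P_K,\qquad B'_s=e^{-s\zeta A}P_{K/2},$$
$$D_s=Q_{B_s}-Q_{B'_s},\qquad\bar D=\frac1\tau\int_0^\tau D_s\,ds,\qquad g=\int_0^\tau\Big(1-\frac s\tau\Big)D_s\,ds .$$
By (2.1), $[B_s]_K+[B_s']_K\lesssim K^{5\eta}$ for $s\le\tau$. By (5.1), $\mathcal L_0D_s=\partial_sD_s$. Hence
$$\mathcal L_0g=\bar D-D_0,\qquad g(\Phi)=O(\tau K^{3/2+15\eta})=O(K^{-1/4}). \tag{5.2}$$

**Proposition 7.** Under $\rho_{N,\ell}$,
$$P_L\big(F_K-F_{K/2}+\mathcal L_0g-dg[\zeta F_M]\big)=O(L^8K^{-\kappa}).$$

*Proof.* We evaluate all functions at $\Phi$ unless stated otherwise. Put $H_s(u)=D_s(u)+(b_{B_s}-b_{B'_s})u$. By Lemma 6 and the second identity in (2.4),
$$P_L\big(\mathcal L_0D_s-dD_s[\zeta F_M]\big)=P_L\,\partial_sH_s+O(L^{3/2}K^{5/3+16\eta}).$$
Integrating against $1-s/\tau$ gives
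$$P_L\big(H_0+\mathcal L_0g-dg[\zeta F_M]\big)=\frac1\tau\int_0^\tau P_LH_s\,ds+O(L^{3/2}K^{-1/4}).$$
Here $P_LH_0=P_L(F_K-F_{K/2})$. By Lemma 5, the right side equals $P_L\bar D(X)+O(L^8K^{-1/240})$. It therefore suffices to prove that
$$S_{\bar D(X)}(k)\lesssim K^{-\eta/30}\qquad\text{for }|k|\le K/8. \tag{5.3}$$

Let $\Omega=\omega_1-\omega_2+\omega_3$ and
$$\mathcal R=\{k_1-k_2+k_3=k,\ \ K/2\le\max_j|k_j|\le3K\}.$$
The average of $e^{-s(\zeta\omega_1+\bar\zeta\omega_2+\zeta\omega_3)}$ over $[0,\tau]$ has modulus at most $\min(1,2/|\tau\Omega|)$, for every $\mu\ge0$. Thus
$$S_{\bar D(X)}(k)\lesssim\iint_{\mathcal R}\frac{\min(1,|\tau\Omega|^{-2})}{\omega_1\omega_2\omega_3}.$$
On $\mathcal R$, at least two of the $|k_j|$ exceed $K/8$. So $\iint_{\mathcal R}(\omega_1\omega_2\omega_3)^{-5/4}\lesssim K^{-3/2}$. By Hölder's inequality, the integral of $(\omega_1\omega_2\omega_3)^{-1}$ over a subset of $\mathcal R$ of measure $\vartheta K^6$ is $\lesssim\vartheta^{1/5}$.

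Let $\varepsilon=K^{-\eta/2}$. The region $|\Omega|>\varepsilon K^2$ contributes $\lesssim K^{-\eta}$. So (5.3) follows if the region $|\Omega|\le\varepsilon K^2$ has measure $\lesssim\varepsilon^{1/3}K^6$.

To see this, fix $k_3$. Let $a$ and $y$ be the first coordinates of $k-k_3$ and of $k_2$, taken in $(-\pi N,\pi N]$. Then
$$\Omega=4N^2\sin\Big(\frac a{2N}\Big)\sin\Big(\frac{2y+a}{2N}\Big)+(\text{terms independent of }y).$$
The set where $|a|\le\varepsilon^{1/3}K$ has measure $\lesssim\varepsilon^{1/3}K^6$. Off this set, the condition $|\Omega|\le\varepsilon K^2$ confines the second sine to an interval of length $2\varepsilon^{2/3}K/N$. There are two cases.

* If $N\ge10K$, the argument of that sine is at most $1/2$ in modulus. So $y$ lies in an interval of length $\lesssim\varepsilon^{2/3}K$.
* If $N<10K$, then $y$ lies in at most two arcs of length $\lesssim N(\varepsilon^{2/3}K/N)^{1/2}\lesssim\varepsilon^{1/3}K$.

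The frequency spacing is at most $2\pi$ and $\varepsilon^{1/3}K\ge1$, so the discrete measure obeys the required bound as well. ∎

**Theorem 8.** Let $u$ be the stationary solution of (1.3). Uniformly in $N$, $\ell$, $\mu\in[0,1]$, $t\in[0,1]$, $L$ and $K\ge2$,
$$\Big\|P_L\int_0^t(F_K-F_{K/2})(u(s))\,ds\Big\|_2\lesssim L^8K^{-\kappa}.$$

*Proof.* Let $\mathcal E\ge1$ be the least constant for which the estimate holds, for the given $N,\ell,\mu$. It is finite because only $K\le2N$ contribute. We shall show that $\mathcal E\lesssim\mathcal E^{3/4}$.

By stationarity and (4.1), for every $p$,
$$\Big\|P_L\int_0^t(F_K-F_{K/2})(u)\,ds\Big\|_p\lesssim tL^8\sqrt{\log2K}. \tag{5.4}$$
Interpolating between $L^2$ and $L^{18}$, the $L^6$ norm of this integral is $\lesssim\mathcal E^{1/4}L^8K^{-\kappa/5}$.

If $K<K_0$ or $L>K^{1/4}$, the desired estimate follows from $F_K(u)=O(K^{3/2})$. Otherwise take $g$ and $M$ as above, and put
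$$Z(t)=\zeta P_{4K}\int_0^t(F-F_M)(u)\,ds,\qquad\tilde u=u+Z.$$
Summing the $L^6$ bound over the scales above $M$ gives
$$\|Z(t)\|_6\lesssim\mathcal E^{1/4}K^8M^{-\kappa/5}=\mathcal E^{1/4}K^{-32}.$$

The polynomial $g$ depends only on the modes $|k|\le3K$. On these modes,
$$d\tilde u=-\zeta\big(A\tilde u-AZ+F_M(u)\big)\,dt+\sqrt{2\mu}\,dW.$$
Itô's formula, which for $\mu=0$ is the chain rule, gives
$$g(\tilde u(t))-g(u(0))=\int_0^t\Big(\mathcal L_0g(\tilde u)-dg(\tilde u)\big[\zeta F_M(u)-\zeta AZ\big]\Big)ds+\sqrt{2\mu}\int_0^tdg(\tilde u)[dW]. \tag{5.5}$$

In all terms except the martingale, replace $\tilde u$ by $u$ and delete $AZ$. By the definition of $g$ and by (5.2), the error is a finite sum of integrals of monomials of degree at most three, with coefficients $\lesssim K$. The factors in these monomials, with $B=B_s$ or $B=B'_s$, satisfy
$$\|Bu\|_6+\|BF_M(u)\|_6\lesssim K^9,\qquad\|BZ\|_6+\|BAZ\|_6\lesssim\mathcal E^{1/4}K^{-29}.$$
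Each monomial has at least one factor containing $Z$. So the error has $L^2$ norm $\lesssim\mathcal E^{3/4}K^{-1}$.

Now apply $P_L$ to (5.5) and consider the martingale. Since $|\hat B|\le1$, the norm of the functional $h\mapsto P_L(Q'_B(\tilde u)Bh)(0)$ on $L^2(\Lambda)$ is at most the $L^2(\Lambda)$ norm of $Q_B'(\tilde u)$ multiplied by the kernel of $P_L$. That kernel has $L^2(\Lambda)$ norm $\lesssim L^{3/2}$. By Itô's isometry and translation invariance, the martingale has $L^2$ norm at most
$$C\tau L^{3/2}\sup\|Q'_B(\tilde u)\|_2\lesssim\tau L^{3/2}K^{1+10\eta}\mathcal E^{1/2}\lesssim L^{3/2}K^{-1/2}\mathcal E^{1/2},$$
where the supremum is over times in $[0,1]$ and over the filters $B_s,B_s'$.

The boundary terms are controlled by (5.2). We conclude that
$$\Big\|P_L\int_0^t\big(\mathcal L_0g-dg[\zeta F_M]\big)(u)\,ds\Big\|_2\lesssim\mathcal E^{3/4}L^{3/2}K^{-1/4}.$$
Each $u(s)$ has law $\rho_{N,\ell}$. So Proposition 7 lets us replace the integrand by $-(F_K-F_{K/2})(u)$, with an error $O(L^8K^{-\kappa})$. Hence $\mathcal E\lesssim\mathcal E^{3/4}$, and $\mathcal E\lesssim1$. ∎

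## 6. Proofs of Theorem 1 and Corollary 2

**Tightness.** Interpolate Theorem 8 with (5.4), and sum over scales. For each $p$ there is $\kappa_p>0$ such that, for $K'\ge K$ and $|t-s|\le1$,
$$\Big\|P_L\int_s^t(F_{K'}-F_K)(u)\,ds'\Big\|_p\lesssim L^8K^{-\kappa_p}|t-s|^{1/2}. \tag{6.1}$$
This includes the case $F_{K'}=F$. With (1.3) and (3.2), it gives
$$\|P_Lu(t)\|_p\lesssim L^{1/2},\qquad\|P_L(u(t)-u(s))\|_p\lesssim L^8|t-s|^{1/2}. \tag{6.2}$$
So the increment is also $\lesssim L^{1/2+8\theta}|t-s|^{\theta/2}$ for every $\theta\in(0,1)$.

We have $\iota f(x)=\sum_{y\in N^{-1}\mathbb Z^3}\check\chi(N(x-y))f(y)$, and $\iota$ commutes with $P_L$. Therefore (6.1) and (6.2) remain true after applying $\iota$, uniformly in $x\in\mathbb R^3$.

If a random function $f$ on $\mathbb R^3$ has frequencies $|k|\le3L$ and $\varepsilon p>3$, the weighted Bernstein inequality gives
$$\mathbb E\sup_x\langle x\rangle^{-\varepsilon p}|f(x)|^p\lesssim L^3\sup_x\mathbb E|f(x)|^p.$$
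Take $\theta$ small and then $p$ large. Kolmogorov's criterion gives uniform Hölder bounds in time for each seminorm of $\mathcal X$. Bounded subsets of $\mathcal X$ are relatively compact, so tightness follows. Part (a) is then immediate.

**Part (b).** Pass to a subsequence along which $(\iota u,\iota W)$ converges jointly in law. The limit of $\iota W$ is a cylindrical Wiener process, and the independence property passes to the limit.

Fix $K$. For $N\ge8K$ there is no aliasing, so $\iota F_K(u)$ is given by (1.2) applied to $\iota u$, with the lattice constant $a_K$. In Fourier variables, that constant is a Riemann sum over a bounded region. It therefore converges to the constant $a_K$ of $\mathbb T^3_{\ell_*}$.

The map $F_K:\mathcal X\to\mathcal S'$ is continuous, and $\omega(k)\to1+|k|^2$ smoothly on compact sets. By Fatou's lemma, (6.1) holds for the limit process. For the same reason, for fixed $t$ and $x$,
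$$\Big\|P_L\Big(u(t)-u(0)+(\mu_*+i)\int_0^t(Au+F_K(u))\,ds-\sqrt{2\mu_*}\,W(t)\Big)(x)\Big\|_2\lesssim_tL^8K^{-\kappa_2}. \tag{6.3}$$

By (6.1), Bernstein's inequality and Kolmogorov's criterion, there is $c>0$ such that
$$\mathbb E\sup_{|t|\le T}\ \sup_{L,x}\ L^{-9}\langle x\rangle^{-1}\Big|P_L\int_0^t(F_{2K}-F_K)(u)\,ds\Big|\lesssim_TK^{-c}.$$
This is summable over dyadic $K$, which proves almost sure convergence. Then (6.3) and continuity in $t$ give (1.4).

Neither (1.3) nor the low frequencies of $\iota u$ depend on $\chi$. So the argument applies to the same limit $u$ with any other cutoff.

**Part (c).** Fix $L$ and a small $t$, and allow constants to depend on $L$. Work on the lattice, far enough along the sequence that $\mu\le t^2$ and $N\ge1/t$. Choose $M\asymp t^{-1/\kappa_p}$, where we may assume $\kappa_p\le1$. By (6.1),
$$P_L(u(t)-u(0))=-\zeta\int_0^tP_LF_M(u(s))\,ds+e,\qquad\|e\|_p\lesssim t. \tag{6.4}$$
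Now (4.1) gives the upper bound.

For the lower bound take $p=2$ and $K\asymp t^{-1/20}$. By Wick's theorem,
$$\mathbb E\big[P_LQ_M(X)\,\overline{P_LQ_K(X)}\big]=2\lambda^2\iiint\chi\Big(\frac{k_1-k_2+k_3}L\Big)^2\prod_{j=1}^3\frac{\chi(k_j/K)}{\omega_j}\gtrsim\log K,$$
because each large dyadic scale below $K/8$ contributes at least a constant.

By (6.2), $\|F_K(u(s))-F_K(u(0))\|_2\lesssim K^9t^{1/2}\lesssim1$ for $0\le s\le t$. Combining this with (4.1) and stationarity, we get
$$\operatorname{Re}\mathbb E\big[P_LF_M(u(s))\,\overline{P_LF_K(u(0))}\big]\ge c\log K-C\sqrt{\log M}\gtrsim\log(1/t).$$
Pair (6.4) with $P_LF_K(u(0))$, whose $L^2$ norm is $\lesssim\sqrt{\log(1/t)}$. The Cauchy–Schwarz inequality gives
$$\|P_L(u(t)-u(0))\|_2\gtrsim t\sqrt{\log(1/t)}.$$
The lower bound in $L^1$ follows by interpolation with the upper bound in $L^4$. Both bounds pass to the limit by uniform integrability. They hold at every $x$ because the limit law is translation invariant.

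**Part (d).** Let $\mathfrak m_K(u)$ be the spatial mean of $|P_Ku|^2-c_{P_K}$. Insert $\Phi=X+v$ in $\mathfrak m_K-\mathfrak m_{K/2}$. There are three kinds of terms.

* The purely Gaussian part is $O(K^{-1/2})$, by the bound on $S_\Xi$ in the proof of Lemma 5.
* The part quadratic in $v$ is $O(K^{-1/3})$, by (3.2).
* The cross terms are sums over $J$ of the means of $2\operatorname{Re}(\overline{BX}\,B\Pi_Jv)$, for $B=P_K$ and $B=P_{K/2}$. They cancel for $J\le K/8$ and vanish for $J\ge8K$. The rest are $O(K^{-1/30})$ by (3.3).

Hence $\|\mathfrak m_{K'}-\mathfrak m_K\|_2\lesssim K^{-1/30}$ for $K'\ge K$. The lattice NLS conserves $\mathfrak m_{2N}$, so
$$\|\mathfrak m_K(u(t))-\mathfrak m_K(u(0))\|_2\lesssim K^{-1/30}.$$
Both bounds pass to the limit, which proves (d). ∎

**Proof of Corollary 2.** Take a sequence $(N,\ell)$ that defines $\rho$. For each fixed $\mu$, Theorem 1 gives a stationary solution with marginal $\rho$. For $\mu=0$, disintegrating its law with respect to $u(0)$ proves the first statement.

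All these laws lie in the closure of one tight family. By a diagonal argument, any limit point as $\mu\to0$ is itself a limit of lattice solutions with $\mu_*=0$. Theorem 1 applies to it, which proves the second statement. ∎

## References

[AC] S. Albeverio, A. B. Cruzeiro, *Global flows with invariant (Gibbs) measures for Euler and Navier–Stokes two dimensional fluids*, Comm. Math. Phys. 129 (1990).

[B1] J. Bourgain, *Periodic nonlinear Schrödinger equation and invariant measures*, Comm. Math. Phys. 166 (1994).

[B2] J. Bourgain, *Invariant measures for the 2D-defocusing nonlinear Schrödinger equation*, Comm. Math. Phys. 176 (1996).

[BB] J. Bourgain, A. Bulut, *Almost sure global well posedness for the radial nonlinear Schrödinger equation on the unit ball II: the 3D case*, arXiv:1302.5409.

[BDNY] B. Bringmann, Y. Deng, A. Nahmod, H. Yue, *Invariant Gibbs measures for the three dimensional cubic nonlinear wave equation*, arXiv:2205.03893.

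[BL] N. Barashkov, P. Laarne, *Invariance of $\phi^4$ measure under nonlinear wave and Schrödinger equations on the plane*, arXiv:2211.16111.

[BTT] N. Burq, L. Thomann, N. Tzvetkov, *Remarks on the Gibbs measures for nonlinear dispersive equations*, arXiv:1412.7499.

[CC] R. Catellier, K. Chouk, *Paracontrolled distributions and the 3-dimensional stochastic quantization equation*, Ann. Probab. 46 (2018).

[DNY1] Y. Deng, A. Nahmod, H. Yue, *Invariant Gibbs measures and global strong solutions for nonlinear Schrödinger equations in dimension two*, Ann. of Math. 200 (2024).

[DNY2] Y. Deng, A. Nahmod, H. Yue, *Invariant Gibbs measure and global strong solutions for the Hartree NLS equation in dimension three*, arXiv:2101.11100.

[GH] M. Gubinelli, M. Hofmanová, *A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory*, arXiv:1810.01700.

[GIP] M. Gubinelli, P. Imkeller, N. Perkowski, *Paracontrolled distributions and singular PDEs*, Forum Math. Pi 3 (2015).

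[GoJ] P. Gonçalves, M. Jara, *Nonlinear fluctuations of weakly asymmetric interacting particle systems*, Arch. Ration. Mech. Anal. 212 (2014).

[GuJ] M. Gubinelli, M. Jara, *Regularization by noise and stochastic Burgers equations*, Stoch. PDE Anal. Comput. 1 (2013).

[H] M. Hoshino, *Global well-posedness of complex Ginzburg–Landau equation with a space-time white noise*, arXiv:1704.04396.

[HIN] M. Hoshino, Y. Inahama, N. Naganuma, *Stochastic complex Ginzburg–Landau equation with space-time white noise*, arXiv:1702.07062.

[KS] S. Kuksin, A. Shirikyan, *Randomly forced CGL equation: stationary measures and the inviscid limit*, J. Phys. A 37 (2004).

[LOTT] P. Linares, F. Otto, M. Tempelmayr, P. Tsatsoulis, *A diagram-free approach to the stochastic estimates in regularity structures*, Invent. Math. 237 (2024).

[LRS] J. Lebowitz, H. Rose, E. Speer, *Statistical mechanics of the nonlinear Schrödinger equation*, J. Stat. Phys. 50 (1988).

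[MoW] A. Moinat, H. Weber, *Space-time localisation for the dynamic $\Phi^4_3$ model*, Comm. Pure Appl. Math. 73 (2020).

[MW] J.-C. Mourrat, H. Weber, *The dynamic $\Phi^4_3$ model comes down from infinity*, Comm. Math. Phys. 356 (2017).

[OT] T. Oh, L. Thomann, *A pedestrian approach to the invariant Gibbs measures for the 2-d defocusing nonlinear Schrödinger equations*, Stoch. PDE Anal. Comput. 6 (2018).

[S] J. Shatah, *Normal forms and quadratic nonlinear Klein–Gordon equations*, Comm. Pure Appl. Math. 38 (1985).

[Z] Y. Zine, *On the inviscid limit of the singular stochastic complex Ginzburg–Landau equation at statistical equilibrium*, arXiv:2212.00604.
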